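\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\qfor}{\quad\text{for }}
\begin{document}

\title[Almost every entire function]{Spiders' webs and wandering domains for almost every entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sum a_nz^n$ be an arbitrary transcendental entire function. We show that, for almost every choice of signs, the escaping set and the fast escaping set of $\sum\pm a_nz^n$ are spiders' webs. No condition on the rate or regularity of growth is needed. We then multiply the coefficients by independent complex Gaussian variables and show that, whenever the order is finite, there is almost surely no simply connected wandering domain. We also decide, in terms of the numbers $|a_n|$, exactly when there is a multiply connected one. In particular, if the order is finite and the lower order is positive, then the conclusion of Sullivan's no wandering domains theorem holds almost surely, although the set of singular values is unbounded.
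\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire function, with iterates $f^n$. The largest open set on which the iterates form a normal family is the \emph{Fatou set} $F(f)$, and its complement is the \emph{Julia set} $J(f)$; see \cite{Be93} for the background that we need. If $U$ is a component of $F(f)$, then $U_n$ denotes the component containing $f^n(U)$. We call $U$ a \emph{wandering domain} if the $U_n$ are all different.

The \emph{escaping set} $I(f)$, first studied in general by Eremenko \cite{Er}, consists of the points whose orbits tend to infinity. Write $M(r,f)=\max_{|z|=r}|f(z)|$, let $M^n(r,f)$ be the iterates of this function of $r$, and take any $R>0$ such that $M(r,f)>r$ for $r\ge R$. Following \cite{RS12}, we put
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R,f)\text{ for all }n\ge 0\}.
\]
The \emph{fast escaping set} $A(f)$ of Bergweiler and Hinkkanen \cite{BH} is the union of the sets $f^{-n}(A_R(f))$. Rippon and Stallard \cite{RS12} found that these sets often have the following structure.

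\begin{defn}
A connected set $E$ is a \emph{spider's web} if $\C$ is the union of an increasing sequence of bounded simply connected domains whose boundaries lie in $E$.
\end{defn}

When $A_R(f)$ is a spider's web, so are $A(f)$ and $I(f)$, and every Fatou component is bounded \cite[Theorems 1.4 and 1.5]{RS12}. This gives the conclusion of Eremenko's conjecture, that all components of $I(f)$ are unbounded, which is false in general \cite{MRW}. It also gives the conclusion of Baker's conjecture \cite{Ba81} on the Fatou components of functions of small growth. Many classes of functions with this structure were found in \cite[Section 8]{RS12} and by Sixsmith \cite{Si11}. Most of them combine a lower bound for $|f|$ with a regularity condition on $M(r,f)$, and the latter cannot simply be dropped \cite{RS13}.

It is natural to ask whether such functions are exceptional or typical, and what the dynamics of a typical entire function is. We answer this in the sense of Littlewood and Offord \cite{LO}: we fix an arbitrary transcendental entire function
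\[
g(z)=\sum_{n=0}^\infty a_nz^n
\]
and multiply its coefficients by independent random variables.

In Section~\ref{Sweb}, we show that $A_R(f)$ is a spider's web for almost every function $f(z)=\sum\pm a_nz^n$, whatever $g$ may be. The same holds for the \emph{Gaussian entire function}
\begin{equation}\label{gauss}
f(z)=\sum_{n=0}^\infty\xi_na_nz^n,
\end{equation}
where the $\xi_n$ are independent and have density $\pi^{-1}e^{-|z|^2}$ in $\C$.

In Section~\ref{Sest}, we collect estimates for \eqref{gauss} when $g$ has finite order. In Section~\ref{Sorbit}, we use them to show that almost surely all but finitely many critical points escape, as do all points outside a set of finite area.

In Section~\ref{Ssimple}, we prove our main result: \emph{if $g$ has finite order, then almost surely $f$ has no simply connected wandering domain}.

In Section~\ref{Smult}, we show that the probability that $f$ has a multiply connected wandering domain is $0$ or $1$, and we give an exact criterion.

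Finally, in Section~\ref{Sfatou}, we describe the Fatou set of almost every function of finite order, and compare our results with earlier work on wandering domains and unbounded Fatou components.

Throughout, $\mu(r)=\max_n|a_n|r^n$ is the maximal term of $g$, and $\nu(r)$ is the largest index at which it is attained. We write $\mu(z)$ for $\mu(|z|)$. The function $\phi(x)=\log\mu(e^x)$ is convex and piecewise linear, with right derivative $\nu(e^x)$. We use the following standard facts:
\begin{gather}
\nu(r)\to\infty,\qquad \frac{\log\mu(r)}{\log r}\to\infty,\qquad \frac{M(2r,f)}{M(r,f)}\to\infty,\qquad\text{as }r\to\infty,\label{F1}\\
|a_n|r^n\le|a_m|r^m(r/s)^{n-m},\qfor m=\nu(s)\text{ and }r,s>0,\label{F2}\\
\sum_n|a_n|r^n\le\frac{\mu(re^h)}{1-e^{-h}},\qfor r,h>0.\label{F3}
\end{gather}
We also put $\sigma(r)=(\sum|a_n|^2r^{2n})^{1/2}\ge\mu(r)$. The open disc with centre $z$ and radius $r$ is $B(z,r)$. The letter $C$ denotes a constant that may change from line to line, and in estimates of probabilities it is not random. In an almost sure statement, the meaning of `large' may depend on the random function.

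\section{Random signs give spiders' webs}\label{Sweb}

In this section $g$ may have any order. We verify the following condition. It is the condition of \cite[Lemma 3.1(a)]{Si11} with $r^m$ replaced by $Cr$, and this change makes regularity of growth unnecessary.

\begin{defn}
A transcendental entire function $f$ has \emph{property} (W) if there is $C>1$ such that, for all large $r$, every path joining $\{|z|=r\}$ to $\{|z|=Cr\}$ contains a point where $|f(z)|\ge M(r,f)$.
\end{defn}

\begin{theo}\label{Tweb}
Let $f(z)=\sum\epsilon_na_nz^n$, where the $\epsilon_n$ are independent and equal to $\pm1$ with probability $\frac12$. Then almost surely $f$ has property \emph{(W)}, and $A_R(f)$, $A(f)$ and $I(f)$ are spiders' webs. The same is true of the function \eqref{gauss}.
\end{theo}

The conclusion survives the operations studied in \cite{Si11}.

\begin{cor}\label{Cweb}
Let $f$ be as in Theorem~\ref{Tweb}. Almost surely, $A_R(h)$ is a spider's web for every finite composition $h$ of functions of the form $f_1+P$, where $f_1$ is $f$, or one of its derivatives or repeated integrals, and $P$ is a polynomial.
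\end{cor}

We need three lemmas. The first is deterministic.

\begin{lemma}\label{LW}
If $f$ has property \emph{(W)}, then $A_R(f)$ is a spider's web. Property \emph{(W)} is preserved by composition and by adding a polynomial.
\end{lemma}

\begin{proof}
For large $r$, let $G(r)$ be the component of $\{|f|<M(r,f)\}$ containing $B(0,r)$. It is simply connected, by the maximum principle, and lies in $B(0,Cr)$. So $f$ maps it properly onto $B(0,M(r,f))$. Put $r_n=2M^{n+n_0}(R,f)$. If $n_0$ is large, then $M(r_n,f)\ge Cr_{n+1}$, by \eqref{F1}. Thus $G(r_n)\supset B(0,M^n(R,f))$, and $G(r_{n+1})$ lies in a bounded component of $\C\setminus f(\partial G(r_n))$. By \cite[Theorem 8.1]{RS12}, these two properties imply that $A_R(f)$ is a spider's web.

Let $f_1$ and $f_2$ have property (W) with constant $C$. A path from $\{|z|=r\}$ to $\{|z|=2Cr\}$ starts at a point where $|f_2|\le M(r,f_2)$, and contains a point $z$ where $|f_2(z)|\ge M(2r,f_2)\ge CM(r,f_2)$. So it contains a point where
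\[
|f_1\circ f_2|\ge M(M(r,f_2),f_1)\ge M(r,f_1\circ f_2).
\]
Also, if $P$ is a polynomial and $r$ is large, then $z$ can be chosen with $|z|\le 2Cr$, and $|f_2(z)+P(z)|\ge M(r,f_2+P)$ by \eqref{F1}.
\end{proof}

The second lemma is the log-integrability theorem of Nazarov, Nishry and Sodin \cite[Corollary 1.2]{NNS}, with exponent $2$.

\begin{lemma}\label{LNNS}
There is an absolute constant $C$ such that, for $f(z)=\sum\epsilon_na_nz^n$ and $r>0$,
\[
\E\int_0^{2\pi}\Big(\log\frac{|f(re^{i\theta})|}{\sigma(r)}\Big)^2d\theta\le C.
\]
\end{lemma}

The third is a well-known consequence of Beurling's projection theorem \cite[Chapter III]{GM}.

\begin{lemma}\label{LB}
Let $u$ be subharmonic in $B(s_0,h)$, with $u\le A$, where $A>0$. If $u\le0$ on a path from $s_0$ to $\partial B(s_0,h)$, then $u(s)\le CA(|s-s_0|/h)^{1/2}$, where $C$ is absolute.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Tweb}]
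Say that an integer $k$ is \emph{crossed} if $|f|\le2\mu(e^k)$ on some path joining $\{|z|=e^k\}$ to $\{|z|=e^{k+3}\}$. If $e^{k-2}<r\le e^{k-1}$, then $M(r,f)\le2\mu(e^k)$, by \eqref{F3}. So (W) holds, with $C=e^5$, if only finitely many $k>0$ are crossed. Let $k$ be large and put $\nu_k=\nu(e^k)$.

Suppose first that $\nu_{k-1}=\nu_{k+3}$. By \eqref{F2}, on $\{|z|=e^{k+1}\}$ we have $|a_nz^n|\le e^{-2|n-\nu_k|}\mu(z)$. Hence $|f|>\frac12\mu(e^{k+1})=\frac12e^{\nu_k}\mu(e^k)$ there, and $k$ is not crossed.

Suppose next that $\nu_{k-1}<\nu_{k+3}$. Put $\psi(x)=\phi(x)-\phi(k)$, so that $\psi(k+1)\ge\nu_k$. There is $x\in[k+1,k+2]$, depending only on $g$ and $k$, such that
\[
\psi(x+2h)\le2\psi(x),\quad\text{where }h=\psi(x)^{-1/2}.
\]
To find it, start at $k+1$ and replace $x$ by $x+2h$ whenever the inequality fails. Each step doubles $\psi$, so the steps have total length at most $C\nu_k^{-1/2}<1$, and the process stops.

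If $k$ is crossed, choose $s_0$ with $\operatorname{Re}s_0=x$ and $e^{s_0}$ on the path. The function $u(s)=\log|f(e^s)|-\phi(k)-1$ is negative on a lift of the path. By \eqref{F3}, on $B(s_0,h)$ we have $u\le2\psi(x)+\log(2/h)\le3\psi(x)$. By Lemma~\ref{LB}, $u\le\psi(x)/4$ on $B(s_0,ch)$, for an absolute constant $c>0$. Hence
\[
\log|f|\le\phi(x)-\tfrac12\psi(x)\le\log\sigma(e^x)-\tfrac12\psi(x)
\]
on an arc of $\{|z|=e^x\}$ of angular length $2ch$. By Lemma~\ref{LNNS} and Markov's inequality, this has probability at most $C/(h\psi(x)^2)\le C\nu_{k-1}^{-3/2}$.

Each value of $\nu_{k-1}$ occurs for at most four $k$ with $\nu_{k-1}<\nu_{k+3}$. So these probabilities are summable, and (W) holds almost surely by the Borel--Cantelli lemma. The statement about spiders' webs follows from Lemma~\ref{LW}. For \eqref{gauss}, note that $(\xi_n)$ and $(\epsilon_n\xi_n)$ have the same distribution, and apply the result conditionally on $(\xi_n)$.
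\end{proof}

The derivatives and integrals of $f$ are, up to polynomials, random series of the same kind. So Corollary~\ref{Cweb} follows from Theorem~\ref{Tweb} and Lemma~\ref{LW}.

\section{Estimates for Gaussian entire functions}\label{Sest}

From now on $f$ is the function \eqref{gauss}. In this section and the next two, $g$ has finite order. We begin with two inequalities which show that adding an independent Gaussian tail is unlikely to produce cancellation.

\begin{lemma}\label{LG}
Let $m\ge1$ and $\sum_{n>m}n^2|b_n|^2<\infty$. Put $Y=\sum_{n>m}\xi_nb_n$ and $X=\sum_{n>m}n\xi_nb_n$. There is an absolute constant $C$ such that, for $x,y\in\C$ and $t>0$,
\begin{align}
\Prob(|y+Y|\le t)&\le\frac{Ct^2}{|y|^2+\E|Y|^2},\label{G1}\\
\Prob(|x+X|\le t|y+Y|)&\le Ct^2\big(|y/x|^2+m^{-2}\big),\qfor x\ne0.\label{G2}
\end{align}
\end{lemma}

\begin{proof}
Both claims are trivial if all $b_n$ vanish. Otherwise put $s^2=\E|Y|^2$. The density of $Y$ is at most $1/(\pi s^2)$. If $t\le|y|/2$, then on $B(-y,t)$ it is also at most $(\pi s^2)^{-1}e^{-|y|^2/4s^2}\le4/(\pi|y|^2)$. This gives \eqref{G1}.

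In \eqref{G2} we may assume that $t\le m/2$. Write $Y=\alpha X+Z$, with $Z$ independent of $X$. Since $\E|Y|^2\le m^{-2}\E|X|^2$, we have $|\alpha|\le1/m$ and $\E|Z|^2\le m^{-2}\E|X|^2$. The event in \eqref{G2} implies that $|x+X|\le2t|y-\alpha x+Z|$. By \eqref{G1}, applied to $X$ conditionally on $Z$, its probability is at most
\[
\frac{Ct^2\,\E|y-\alpha x+Z|^2}{|x|^2+\E|X|^2}\le Ct^2\big(|y/x|^2+m^{-2}\big).\qedhere
\]
\end{proof}

Since $g$ has finite order, we can fix $\rho\ge1$ such that $n|a_n|\le n^{-2n/\rho}$ for large $n$. Then
\begin{equation}\label{tail}
|a_n|r^n\le n^{-n/\rho},\qfor\text{large }n\ge r^\rho.
\end{equation}
We put
\[
b=7\rho,\qquad K=4b,\qquad D=z\frac{d}{dz},\qquad d(z,w)=\min\{|s|:z=we^s\}.
\]
The next lemma gives upper bounds.

\begin{lemma}\label{Lupper}
Almost surely, $1/n\le|\xi_n|\le n$ for large $n$, and the following holds for large $w$. If $d(z,w)\le|w|^{-\rho}$, then $\nu(|z|)\le|w|^\rho$ and $e^{-1}\le\mu(z)/\mu(w)\le e$, and for every set $S$ of indices
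\begin{equation}\label{U1}
\sum_{n\in S}(1+n)^3|\xi_na_nz^n|\le|w|^{6\rho}\max_{n\in S}|a_nw^n|+1.
\end{equation}
In particular, $|D^lf(z)|\le|w|^b\mu(w)$ for $l\le3$, and
\begin{equation}\label{U2}
|D^lf(z)-D^lf(w)|\le|w|^b\mu(w)\,d(z,w),\qfor l\le2.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $\xi_n$ follow from the Borel--Cantelli lemma. For $n>|w|^\rho$ we have $|a_nz^n|\le2^nn^{-n/\rho}$, by \eqref{tail}. So these terms contribute at most $1$ to \eqref{U1}, and $\nu(|z|)\le|w|^\rho$. This bound on the slope of $\phi$ gives the estimate for $\mu(z)/\mu(w)$. There are at most $2|w|^\rho$ remaining terms, and each is at most $8e|w|^{4\rho}|a_nw^n|$. This proves \eqref{U1}, and the rest follows.
\end{proof}

The final lemma of this section shows that the large zeros and critical points of $f$ are simple, in a quantitative sense.

\begin{lemma}\label{Lsimple}
Almost surely, for all large $z$,
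\[
|f(z)|+|Df(z)|\ge|z|^{-K}\mu(z)\quad\text{and}\quad|Df(z)|+|D^2f(z)|\ge|z|^{-K}\mu(z).
\]
\end{lemma}

\begin{proof}
Choose a countable set $\mathcal N$, with $O(r^{2K+2b})=O(r^{10b})$ points in $\{r\le|w|<2r\}$, such that every large $z$ satisfies $d(z,w)\le|w|^{-K-b}$ for some $w\in\mathcal N$. If the first inequality fails at a large $z$, then by Lemma~\ref{Lupper}
\begin{equation}\label{net}
|f(w)|+|Df(w)|\le5|w|^{-K}\mu(w).
\end{equation}
Let $\nu=\nu(|w|)$ and $\mu'=\max_{n\ne\nu}|a_nw^n|$. If $\mu'\le|w|^{-2b}\mu(w)$, then \eqref{U1} and $|\xi_\nu|\ge1/\nu$ give $|f(w)|\ge\frac12|w|^{-\rho}\mu(w)$, so \eqref{net} is false.

Otherwise, consider $Z=Df(w)-\nu f(w)$. This is a Gaussian variable, independent of $\xi_\nu$, with variance at least $|w|^{-4b}\mu(w)^2$. Now \eqref{net} implies that $|Z|\le5|w|^{\rho-K}\mu(w)$, which has probability at most $25|w|^{2\rho-2K+4b}$. Given all $\xi_n$ with $n\ne\nu$, the probability that $|f(w)|\le5|w|^{-K}\mu(w)$ is at most $25|w|^{-2K}$. So \eqref{net} has probability $O(|w|^{5b-4K})=O(|w|^{-11b})$, which is summable over $\mathcal N$.

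For the second inequality, apply the first to $Df$. The coefficients $na_n$ also satisfy \eqref{tail}, and their maximal term is at least $\mu(z)$ for large $z$.
\end{proof}

\section{Orbits of critical points}\label{Sorbit}

In this section we follow the orbits of the critical points of $f$, and of points chosen independently of $f$. We say that $z$ is \emph{high} if
\[
|f(z)|\ge|z|^{-4K}\mu(z),
\]
and for an entire function $h$ we put $\kappa_h(z)=|Dh(z)/h(z)|$.

\begin{theo}\label{Torbit}
Suppose that $g$ has finite order. Then almost surely there is $r_0>1$ such that the following hold.
\begin{enumerate}
\item[(a)] If $c$ is a critical point of $f$ with $|c|\ge r_0$, and $w=f^k(c)$ with $k\ge1$, then $|w|\ge|c|^{2^k}$ and $|f(w)|\ge\mu(w)/|w|$.
\item[(b)] If $\zeta\in\mathbb Q+i\mathbb Q$, $|\zeta|\ge r_0$ and all the points $f^k(\zeta)$, $k\ge0$, are high, then $\kappa_f(f^k(\zeta))\ge2$ for all large $k$.
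\item[(c)] The set $\C\setminus I(f)$ has finite area.
\end{enumerate}
\end{theo}

An orbit that reaches modulus $T$ through high points has spent its past in a disc of radius $T^{o(1)}$, where $f$ is very close to a partial sum. The omitted coefficients are independent of this partial sum, but they decide what happens at the next step. We need two partial sums, because the shorter one locates the orbit only to within a power of $T$.

For large $j$ put
\[
T=T_j=\exp(2^j),\qquad N=N_j=\lfloor T^{1/100}\rfloor,\qquad\mu_N(w)=\max_{n\le N}|a_nw^n|.
\]
Let $m=m_j$ be the largest index at which $\mu_N(T^{1/2})$ is attained. As in \eqref{F2},
\begin{equation}\label{mdom}
|a_nz^n|\le|a_mz^m|\big(|z|/T^{1/2}\big)^{n-m},\qfor n\le N.
\end{equation}
Since $\nu(T^{1/(100\rho)})\le N$, and the maximising index increases with the radius,
\begin{equation}\label{mlow}
m\ge\nu(T^{1/(100\rho)}).
\end{equation}
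The two partial sums are
\[
q(z)=\sum_{n\le m}\xi_na_nz^n\quad\text{and}\quad p(z)=\sum_{n\le N}\xi_na_nz^n.
\]
For $h\in\{p,q\}$, let $w_h(\zeta)$ be the first point of modulus at least $T/2$ on the orbit of $\zeta$ under $h$. If there is none, put $w_h(\zeta)=T$.

We need three preparatory lemmas. The first says that orbits of $f$ are shadowed by orbits of $p$ and $q$.

\begin{lemma}\label{Lshadow}
Almost surely there is $r_0$ with the following property. Let $|z_0|\ge r_0$ and $z_i=f^i(z_0)$. Suppose that $z_0,\dots,z_{k-1}$ are high, where $k\ge1$, and that $T\le|z_k|<T^2$, where $T=T_j$. Then $|z_0|\le T^{1/100}$, and
\begin{equation}\label{shadow}
d(w_q(\zeta_q),z_k)\le T^{-1/3},\qquad d(w_p(\zeta_p),z_k)\le e^{-N/2}
\end{equation}
for $\zeta_q=\zeta_p=z_0$. If $f'(z_0)=0$, then \eqref{shadow} also holds for some critical points $\zeta_q$ of $q$ and $\zeta_p$ of $p$.
\end{lemma}

\begin{proof}
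Let $\varepsilon=1/(10^4K)$. If $r_0$ is large, then so is $j$, and $|z_i|\le|z_{i+1}|^\varepsilon$ for $i<k$, by \eqref{F1}. Hence
\[
\Pi:=\prod_{i<k}|z_i|\le|z_k|^{2\varepsilon}\le T^{4\varepsilon}.
\]
Put $\eta_p=e^{-N}$ and $\eta_q=T^{-2/5}$. We claim that, for $h\in\{p,q\}$ and $l=0,1$,
\begin{equation}\label{err}
|D^l(f-h)(z)|\le\eta_h\mu(z),\qfor r_0/2\le|z|\le2T^{4\varepsilon}.
\end{equation}
Indeed $|z|^\rho\le N$, so the terms with $n>N$ contribute at most $e^{-N}$, by \eqref{tail}. Those with $m<n\le N$ contribute at most $N^3|z|T^{-1/2}\mu(z)\le T^{-0.45}\mu(z)$, by \eqref{mdom}.

Fix $h$, write $\eta=\eta_h$, and let $\zeta$ be any point with $d(\zeta,z_0)\le|z_0|^{2K}\eta$. Put $\zeta_i=h^i(\zeta)$ and $e_i=\max\{\eta,d(\zeta_i,z_i)\}$. Suppose that $i<k$ and $e_i\le T^{-1/3}$. Since $z_i$ is high, \eqref{U2} and \eqref{err} give
\[
|\zeta_{i+1}-z_{i+1}|\le2|z_i|^be_i\mu(z_i)\le2|z_i|^{b+4K}e_i|z_{i+1}|\le\tfrac12|z_{i+1}|.
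\]
Thus $e_{i+1}\le4|z_i|^{b+4K}e_i\le|z_i|^{5K}e_i$. By induction,
\[
e_i\le\Pi^{7K}\eta\le T^{1/100}\eta\le T^{-1/3},\qfor i\le k.
\]
In particular $|\zeta_i|<T/2$ for $i<k$, and $w_h(\zeta)=\zeta_k$. This gives \eqref{shadow} for any such $\zeta$, including $\zeta=z_0$.

Finally, let $f'(z_0)=0$ and $t=|z_0|^{2K}\eta$. For $|s|=t$, Lemma~\ref{Lupper}, \eqref{err} and Lemma~\ref{Lsimple} give
\[
|Dh(z_0e^s)-sD^2f(z_0)|\le(|z_0|^bt^2+3\eta)\mu(z_0)<|z_0|^{-K}t\mu(z_0)\le|sD^2f(z_0)|.
\]
By Rouch\'e's theorem, $h$ has a critical point $\zeta$ with $d(\zeta,z_0)<t$.
\end{proof}

Let $\F_n$ be the $\sigma$-algebra generated by $\xi_0,\dots,\xi_n$. Let $G_j\in\F_m$ be the event that $|\xi_m|\ge1/N$ and $|\xi_n|\le N$ for $n\le m$. Almost surely $G_j$ holds for all large $j$. The second lemma concerns the inequalities
\begin{align}
|p(u)|&\ge T^{-1/10}\mu_N(u),\label{good1}\\
|f(v)|&\ge T^{-1/10}\max\Big\{|p(v)|,\ \max_{n>N}|a_nv^n|\Big\}.\label{good2}
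\end{align}

\begin{lemma}\label{Lprob}
Let $j$ be large. Let $u$ be an $\F_m$-measurable point and $v$ an $\F_N$-measurable point, both of modulus at least $T/2$.
\begin{enumerate}
\item[(a)] The probability that $G_j$ holds and \eqref{good1} or \eqref{good2} fails is at most $CT^{-1/6}$.
\item[(b)] The probability that $G_j$ holds, $\kappa_p(v)\ge\frac12\kappa_p(u)-1$ and $\kappa_f(v)\le6$ is at most $Cm^{-3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $G_j$, inequality \eqref{mdom} gives
\[
\sum_{n<m}(1+n)|\xi_na_nu^n|\le2N^3T^{-1/2}|a_mu^m|.
\]
Since $|\xi_m|\ge1/N$, it follows that
\begin{equation}\label{qdom}
|q(u)|\ge\frac{|a_mu^m|}{2N}\quad\text{and}\quad\kappa_q(u)\ge\frac m2.
\end{equation}

(a) By \eqref{mdom}, $\mu_N(u)$ is attained at an index $n\ge m$. So, by \eqref{qdom},
\[
|q(u)|^2+\sum_{m<n\le N}|a_nu^n|^2\ge\Big(\frac{\mu_N(u)}{2N}\Big)^2.
\]
By \eqref{G1}, applied conditionally on $\F_m$, the probability that $G_j$ holds and \eqref{good1} fails is at most $CN^2T^{-1/5}\le CT^{-1/6}$. By \eqref{G1}, applied conditionally on $\F_N$, the probability that \eqref{good2} fails is at most $CT^{-1/5}$.

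(b) The first two conditions are $\F_N$-measurable. By \eqref{G2},
\[
\Prob(\kappa_f(v)\le6\mid\F_N)\le C\big(\kappa_p(v)^{-2}+N^{-2}\big).
\]
So the probability in question is at most $C\,\E[\mathbf 1_{G_j}\min\{1,\kappa_p(u)^{-2}\}]+CN^{-2}$. By \eqref{G2}, applied conditionally on $\F_m$, and \eqref{qdom}, the probability that $G_j$ holds and $\kappa_p(u)\le t$ is at most $Ct^2/m^2$. Hence the expectation is at most
\[
\int_0^1\min\Big\{1,\frac{C}{sm^2}\Big\}\,ds\le\frac{C\log m}{m^2}.
\]
Since $m\le N$, this proves (b).
\end{proof}

The third lemma transfers these estimates to the true orbit.

\begin{lemma}\label{Ltransfer}
Almost surely the following holds for large $j$. Suppose that $T\le|w|<T^2$, $d(u,w)\le T^{-1/3}$ and $d(v,w)\le e^{-N/2}$, and that \eqref{good1} and \eqref{good2} hold. Then
\[
|f(w)|\ge\frac{\mu(w)}{|w|},\qquad\kappa_p(v)\ge\tfrac12\kappa_p(u)-1,\qquad\kappa_f(w)\ge\tfrac12\kappa_f(v)-1.
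\]
\end{lemma}

\begin{proof}
We have $d(u,v)\le2T^{-1/3}$, and $p$ has degree at most $N$. So $\mu_N(v)\le2\mu_N(u)$ and, by \eqref{good1},
\[
|D^lp(v)-D^lp(u)|\le CN^4T^{-1/3}\mu_N(u)\le\tfrac12|p(u)|,\qfor l=0,1.
\]
This gives the second claim, and also $|p(v)|\ge\frac14T^{-1/10}\mu_N(v)$. By \eqref{good2},
\[
|f(v)|\ge\tfrac14T^{-1/5}\mu(v)\ge\tfrac1{12}T^{-1/5}\mu(w).
\]
Now \eqref{U2} gives $|D^lf(w)-D^lf(v)|\le T^{2b}e^{-N/2}\mu(w)\le\frac12|f(v)|$ for $l=0,1$. The other two claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Torbit}]
(a) Each of $q$ and $p$ has at most $N$ critical points, which can be listed measurably with respect to $\F_m$ and $\F_N$ respectively. Since $\sum_jN_jT_j^{-1/6}<\infty$, Lemma~\ref{Lprob}(a) shows that almost surely, for all large $j$, \eqref{good1} holds at $u=w_q(\zeta)$ for every critical point $\zeta$ of $q$, and \eqref{good2} holds at $v=w_p(\zeta)$ for every critical point $\zeta$ of $p$.

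Take $r_0$ large, so that in particular $|f(z)|\ge|z|^2$ at every high point with $|z|\ge r_0$. A critical point $c$ with $|c|\ge r_0$ is high, by Lemma~\ref{Lsimple}. If $c,\dots,f^{k-1}(c)$ are high, then Lemmas~\ref{Lshadow} and~\ref{Ltransfer} show that $w=f^k(c)$ satisfies $|f(w)|\ge\mu(w)/|w|$. So $w$ is high, and (a) follows by induction.

(b) Call $j$ \emph{quiet} if $\nu(T^{1/(100\rho)})=\nu(T^4)$, and \emph{active} otherwise. Let $j$ be large and quiet, and let $\nu\le N$ be the common value. If $T\le|w|<T^2$, then $|a_nw^n|\le T^{-|n-\nu|/2}|a_\nu w^\nu|$, by \eqref{F2}. Hence
\[
\sum_{n\ne\nu}(1+n)|\xi_na_nw^n|\le CN^2T^{-1/2}|a_\nu w^\nu|.
\]
Since $|\xi_\nu|\ge1/N$, we obtain $\kappa_f(w)\ge\nu/2\ge2$.

If $j$ is active and $j'\ge j+\log_2(400\rho)$, then
\[
\nu(T_{j'}^{1/(100\rho)})\ge\nu(T_j^4)>\nu(T_j^{1/(100\rho)}).
\]
So each value of $\nu(T_j^{1/(100\rho)})$ occurs for a bounded number of active $j$. By \eqref{mlow}, the sum of $m_j^{-3/2}$ over active $j$ converges.

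Fix $\zeta\in\mathbb Q+i\mathbb Q$, and put $u=w_q(\zeta)$ and $v=w_p(\zeta)$. By Lemma~\ref{Lprob}, almost surely \eqref{good1} and \eqref{good2} hold for all large $j$, and the event in Lemma~\ref{Lprob}(b) occurs for only finitely many active $j$. Suppose that $\zeta$ is as in (b), and that $w=f^k(\zeta)$ satisfies $T_j\le|w|<T_j^2$ with $j$ large and active. By Lemmas~\ref{Lshadow} and~\ref{Ltransfer}, $\kappa_p(v)\ge\frac12\kappa_p(u)-1$. Hence $\kappa_f(v)>6$, and so $\kappa_f(w)\ge2$. There are only countably many $\zeta$, so (b) follows.

(c) Let $Z_j$ be the set of $\zeta$ with $|\zeta|\le T^{1/100}$ for which $G_j$ holds and either \eqref{good1} fails at $w_q(\zeta)$ or \eqref{good2} fails at $w_p(\zeta)$. By Lemma~\ref{Lprob}(a) and Fubini's theorem, its expected area is at most $CT^{1/50-1/6}$. Also, the probability that $z$ is not high is at most $|z|^{-8K}$. So almost surely there is a set of finite area which contains $B(0,r_0)$, every $Z_j$ and every point that is not high. The induction in (a) shows that all points outside this set escape.
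\end{proof}

\section{Absence of simply connected wandering domains}\label{Ssimple}

We can now prove our main result.

\begin{theo}\label{Tmain}
Suppose that $g$ has finite order. Then almost surely the function \eqref{gauss} has no simply connected wandering domain.
\end{theo}

Theorem~\ref{Torbit} says nothing about the finitely many critical points in $B(0,r_0)$. The next lemma shows that they do not matter: a wandering domain must stay close to the other critical orbits. It was prompted by Ye's elementary proof of Sullivan's theorem and its use by Prochorov, Rempe and Waterman \cite{PRW} to exclude wandering domains with bounded orbit; see also Drach, Pardo-Sim\'on and U\v{c}akar \cite{DPU}. We claim no originality for the method of comparing hyperbolic areas, but we give a complete proof of the statement that we need.

We write $\lambda_X$ for the density of the hyperbolic metric of curvature $-1$ on $X$, and $\area_X$ for the corresponding area.

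\begin{lemma}\label{Larea}
Let $f$ be a transcendental entire function whose singular values lie in $P\cup V$, where $V$ is finite and $P$ is closed and discrete, with $f(P)\subset P\subset I(f)$. Let $U$ be a wandering domain such that every $U_n$ is simply connected, and let $E\subset U$ be compact. Then $f^n\to\infty$ uniformly on $E$, and there is $C$ such that
\begin{equation}\label{near}
\min\{|z|,\dist(z,P)\}\le C\dist(z,\partial U_n),\qfor z\in f^n(E)\text{ and large }n.
\end{equation}
\end{lemma}

\begin{proof}
By Koebe's theorems, if $z,z'\in U_n$ are at bounded hyperbolic distance, then $|z-z'|\le C\dist(z,\partial U_n)$. So if $P$ meets some $U_n$, the lemma follows from the Schwarz--Pick lemma. Assume that it does not. Replacing $U$ by one of the $U_n$, we may also assume that no $U_n$ meets $V$. Then each map $f:U_n\to U_{n+1}$ is conformal.

We use the following fact. If $(A_k)$ is an increasing sequence of closed sets with connected hyperbolic complements, and $W$ is a component of the complement of $\overline{\bigcup A_k}$, then $\lambda_{\C\setminus A_k}$ increases to $\lambda_W$ on $W$. Indeed, the universal covering maps that send $0$ to a given point of $W$ form a normal family. By Hurwitz's theorem and the open mapping theorem, each limit function maps into $W$.

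Let $\Delta\supset E$ be a hyperbolic disc in $U$ with $\area_U(\Delta)>2\pi\#V+1$. Repelling cycles are dense in $J(f)$, and $U$ is a component of $\C\setminus(J(f)\cup P)$. So there is a finite union $Q$ of repelling cycles, with $\#Q\ge2$, such that $X=\C\setminus(P\cup Q)$ satisfies
\begin{equation}\label{big}
\area_X(\Delta)>2\pi\#V+1.
\end{equation}
Put $X'=X\setminus V$. Then $\lambda_{X'}\ge\lambda_X$, and
\begin{equation}\label{defect}
\int_{X'}(\lambda_{X'}^2-\lambda_X^2)\,dx\,dy\le2\pi\#V.
\end{equation}
If $P$ is finite, this follows from the Gauss--Bonnet formula, by which the plane with $k$ punctures has area $2\pi(k-1)$. In general we exhaust $P$ by finite sets, and use the fact above and Fatou's lemma.

The map $f:f^{-1}(X')\to X'$ is a covering, and $f^{-1}(X')\subset X$ because $P\cup Q$ is forward invariant. Hence $\lambda_X(z)\le\lambda_{X'}(f(z))|f'(z)|$ on $f^{-1}(X')$. With $\Delta_n=f^n(\Delta)$, this gives
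\[
\area_X(\Delta_{n-1})\le\area_{X'}(\Delta_n)=\area_X(\Delta_n)+\int_{\Delta_n}(\lambda_{X'}^2-\lambda_X^2)\,dx\,dy.
\]
The sets $\Delta_n$ are disjoint. Summing, and using \eqref{big} and \eqref{defect}, we obtain
\begin{equation}\label{one}
\area_X(\Delta_n)>1,\qfor n\ge0.
\end{equation}

There is $C_1$, independent of $n$, such that $\Delta_n\subset B(z,C_1\delta)$ whenever $z\in\Delta_n$ and $\delta=\dist(z,\partial U_n)$. Also $\delta\le\dist(z,J(f))$. So if infinitely many $\Delta_n$ met a fixed disc, they would all lie in some larger disc. That disc contains only finitely many punctures of $X$, and so has finite $X$-area. This contradicts \eqref{one}. Thus $f^n\to\infty$ uniformly on $\Delta$.

Finally, $\lambda_X\le2/\dist(\cdot,P\cup Q)$. If $\dist(z,P\cup Q)\ge5C_1\delta$, then $\area_X(\Delta_n)\le\pi/4$, again contradicting \eqref{one}. Since $\dist(z,Q)\ge|z|/2$ for large $n$, this proves \eqref{near}.
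\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
We assume the conclusions of Theorems~\ref{Tweb} and~\ref{Torbit} and of Lemmas~\ref{Lupper} and~\ref{Lsimple}. By property (W), $f$ has no finite asymptotic value. Let
\[
P=\{f^k(c):f'(c)=0,\ |c|\ge r_0,\ k\ge1\},\qquad V=\{f(c):f'(c)=0,\ |c|<r_0\}.
\]
By Theorem~\ref{Torbit}(a), $P$ is a closed discrete subset of $I(f)$. So $P$ and $V$ satisfy the hypotheses of Lemma~\ref{Larea}.

Suppose that $U$ is a simply connected wandering domain. All Fatou components are bounded, so the maps $f:U_n\to U_{n+1}$ are proper. Hence every $U_n$ is simply connected. We may assume that no $U_n$ contains $0$. The Schwarz--Pick lemma and Koebe's one-quarter theorem then give
\begin{equation}\label{koebe}
|(f^k)'(z)|\le\frac{4|f^k(z)|}{\dist(z,\partial U_n)},\qfor z\in U_n\text{ and }k\ge1.
\end{equation}

Let $E$ be a closed disc in $U$. We claim that every $z\in f^n(E)$ is high when $n$ is large. By Lemma~\ref{Larea}, $r=|z|$ is large. Put $\delta=\dist(z,\partial U_n)$.

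If $\delta\ge r^{-2K}$, then $|Df(z)|\le4r^{2K+1}|f(z)|$, by \eqref{koebe}. Lemma~\ref{Lsimple} gives $5r^{2K+1}|f(z)|\ge r^{-K}\mu(z)$, and so $z$ is high.

If $\delta<r^{-2K}$, then by \eqref{near} there is $w\in P$ with $|z-w|\le Cr^{-2K}$. By \eqref{U2} and Theorem~\ref{Torbit}(a),
\[
|f(z)|\ge\big(|w|^{-1}-C|w|^{b-2K}\big)\mu(w)\ge\frac{\mu(w)}{2|w|},
\]
and again $z$ is high. This proves the claim.

Take $n$ large. Since $f^n(E)$ has interior, it contains a point $\zeta\in\mathbb Q+i\mathbb Q$, and by the claim Theorem~\ref{Torbit}(b) applies to $\zeta$. So there is a point $z$ on the orbit of $\zeta$ such that $\kappa_f(f^i(z))\ge2$ for all $i\ge0$. By the chain rule,
\[
\left|\frac{z(f^k)'(z)}{f^k(z)}\right|=\prod_{i<k}\kappa_f(f^i(z))\ge2^k,\qfor k\ge1.
\]
This contradicts \eqref{koebe}, and the proof is complete.
\end{proof}

The use of the logarithmic derivative in this last step is familiar; see, for example, \cite{Si15}.

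\section{Functions with multiply connected wandering domains}\label{Smult}

In this section $g$ may again have any order. Every multiply connected Fatou component is a wandering domain \cite{Ba84}. We show that the existence of such a component is decided by the iteration of the real function $\phi$. Let $\Sigma$ be the set of corners of $\phi$, that is, the set of $x$ for which $\mu(e^x)$ is attained by more than one index.

\begin{defn}
The function $g$ has a \emph{wandering interval} if there is a compact interval $I$, of positive length, such that $\phi^k\to\infty$ on $I$ and $\phi^k(I)\cap\Sigma=\emptyset$ for all $k\ge0$.
\end{defn}

\begin{theo}\label{Tmult}
The probability that the function \eqref{gauss} has a multiply connected wandering domain is $1$ if $g$ has a wandering interval, and $0$ otherwise.
\end{theo}

We need two lemmas. The first is due to Bergweiler, Rippon and Stallard \cite[Theorems 1.1 and 1.2]{BRS}.

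\begin{lemma}\label{LBRS}
Let $U$ be a multiply connected wandering domain of $f$, let $z_0\in U$, and put $r_k=|f^k(z_0)|$. Then $r_k\to\infty$, and $\log|f^k|/\log r_k$ converges in $U$ to a non-constant harmonic function. Moreover, there is $\alpha\in(0,1)$ such that $U_k\supset\{r_k^{1-\alpha}<|z|<r_k^{1+\alpha}\}$ for large $k$.
\end{lemma}

The second relates $f$ to $\phi$.

\begin{lemma}\label{Lcorner}
Almost surely the following hold for all large $x$.
\begin{enumerate}
\item[(a)] If $x\in\Sigma$, then $f$ has a zero $z$ with $\big|\log|z|-x\big|\le2\sqrt x$.
\item[(b)] If $\dist(x,\Sigma)\ge\sqrt x$ and $|z|=e^x$, then $\big|\log|f(z)|-\phi(x)\big|\le\sqrt x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each large integer $k$ such that $[k,k+1)$ meets $\Sigma$, choose one point $x$ of the intersection, and put $t=\sqrt k$. Let $S(y)=\log\sigma(e^y)$, and let $L(y)$ be the mean value of $\log|f|$ on $\{|z|=e^y\}$. Since $f(z)/\sigma(|z|)$ is a standard complex Gaussian variable, $\E|L(y)-S(y)|^4\le C$. So almost surely, for large $k$, we have $|L-S|\le t/8$ at the three points $x$ and $x\pm t$.

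The weights $\omega_n=|a_n|^2e^{2nx}/\sigma(e^x)^2$ have sum $1$, and each is at most $\frac12$ because $x\in\Sigma$. Hence $\sum_{n>n'}\omega_n\omega_{n'}\ge\frac14$, and
\[
S(x+t)+S(x-t)-2S(x)=\tfrac12\log\sum_{n,n'}\omega_n\omega_{n'}e^{2t(n-n')}\ge t-\log2.
\]
Thus $L$ is not linear on $[x-t,x+t]$, and (a) follows from Jensen's formula.

(b) Let $k=\lfloor x\rfloor$ and $\nu=\nu(e^k)$. By \eqref{F2}, $|a_nz^n|\le e^{-\sqrt k|n-\nu|}\mu(z)$, with equality for $n=\nu$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for large $k$,
\[
e^{-\sqrt k/3}\le|\xi_\nu|\le e^{\sqrt k/3}\quad\text{and}\quad\sum_{n\ne\nu}|\xi_n|e^{-\sqrt k|n-\nu|}\le e^{-\sqrt k/2}.
\]
This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmult}]
We assume the conclusions of Lemma~\ref{Lcorner}. For large $x$, and $\nu=\nu(e^x)$, we have $|a_\nu|\le1$ and so $\phi(x)\le\nu x$. Therefore
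\begin{equation}\label{margin}
0\le x'\le\phi(x)+\sqrt x\quad\text{implies}\quad\sqrt{x'}\le(\nu-1)\sqrt x.
\end{equation}

Suppose first that $I$ is a wandering interval. Put $I_k=\phi^k(I)$, and let $\nu_k$ be the slope of $\phi$ on $I_k$. Then $|I_{k+1}|=\nu_k|I_k|$ and, for large $k$, $\max I_{k+1}\le\nu_k\max I_k$. So $|I_k|/\max I_k$ is bounded below, and the open set
\[
J_k=\{x\in I_k:\dist(x,\partial I_k)>\sqrt x\}
\]
is non-empty for large $k$. Let $x=\log|z|\in J_k$ and $x'=\log|f(z)|$. The point $\phi(x)\in I_{k+1}$ is at distance more than $\nu_k\sqrt x$ from $\partial I_{k+1}$. So $x'\in J_{k+1}$, by Lemma~\ref{Lcorner}(b) and \eqref{margin}. Hence the sets $\{z:\log|z|\in J_k\}$ lie in $F(f)$ for large $k$. They contain circles that surround points of $J(f)$, and so $f$ has a multiply connected Fatou component.

Conversely, suppose that $f$ has a multiply connected wandering domain $U$. Take $z_0$ and $\alpha$ as in Lemma~\ref{LBRS}, and put $x_k=\log|f^k(z_0)|$. There is $z_1\in U$ such that $y_k=\log|f^k(z_1)|$ satisfies $1<\lim y_k/x_k<1+\alpha/2$. For large $k$ the function $f$ has no zeros in $U_k$. So, by Lemma~\ref{Lcorner}(a), $\Sigma$ does not meet $[(1-\frac23\alpha)x_k,(1+\frac23\alpha)x_k]$. Let $\nu_k$ be the slope of $\phi$ on this interval. By Lemma~\ref{Lcorner}(b) and \eqref{margin},
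\[
\phi(x_k+\sqrt{x_k})\ge x_{k+1}+(\nu_k-1)\sqrt{x_k}\ge x_{k+1}+\sqrt{x_{k+1}},
\]
and similarly $\phi(y_k-\sqrt{y_k})\le y_{k+1}-\sqrt{y_{k+1}}$. Thus, for large $k$, each interval $[x_k+\sqrt{x_k},\,y_k-\sqrt{y_k}]$ is mapped into the next, and so is a wandering interval.
\end{proof}

Wandering intervals do occur. Start with $\phi(x)=3x$ near $I=[1,2]$, and continue $\phi$ to the right, increasing its slope by one at a point between $\phi^k(I)$ and $\phi^{k+1}(I)$ for each $k$. This defines a function $g$ of order zero. So the words `simply connected' cannot be removed from Theorem~\ref{Tmain}. On the other hand, we have the following.

\begin{lemma}\label{Lnone}
If $g$ has finite order and positive lower order, then $g$ has no wandering interval.
\end{lemma}

\begin{proof}
By \eqref{F3} and Cauchy's inequality, there are $0<\alpha<\beta$ such that $e^{\alpha x}\le\phi(x)\le e^{\beta x}$ for large $x$. Put $\theta=\alpha/(2\beta)$. Then $\phi(\theta x)\le\phi(x)^{1/2}$, and so, by convexity,
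\[
\nu(e^x)\ge\frac{\phi(x)-\phi(\theta x)}{(1-\theta)x}\ge\Big(1+\frac\theta2\Big)\frac{\phi(x)}x,\qfor\text{large }x.
\]
If $\phi$ is linear on $[x,y]$, it follows that $\phi(y)/\phi(x)-1\ge(1+\theta/2)(y/x-1)$. So the images $[x_k,y_k]$ of a wandering interval would satisfy $y_k/x_k\to\infty$. But linearity on $[x_k,y_k]$ gives $e^{\alpha y_k}\le\phi(y_k)\le2y_ke^{\beta(x_k+1)}$, and so $y_k/x_k$ is bounded.
\end{proof}

\section{The Fatou set of almost every entire function}\label{Sfatou}

In this section we combine our results and relate them to earlier work. The first theorem describes the whole Fatou set.

\begin{theo}\label{Tfatou}
Suppose that $g$ has finite order, and let $f$ be given by \eqref{gauss}. Almost surely every Fatou component of $f$ is bounded, and $f$ has a wandering domain if and only if $g$ has a wandering interval. If $a_n\ne0$ for all $n$, then almost surely the rest of $F(f)$ is the union of finitely many attracting basins, possibly none.
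\end{theo}

\begin{proof}
The first statement follows from Theorems~\ref{Tweb}, \ref{Tmain} and~\ref{Tmult}. In particular there are no Baker domains, since these are unbounded. Each attracting cycle attracts a singular value, and all but finitely many singular values escape. So there are only finitely many attracting cycles.

By the classification of periodic Fatou components, it remains to exclude indifferent cycles. Fix a period $l$ and the values of $\xi_n$ for $n\ge2l$. Let $z_1,\dots,z_l$ be distinct, put $z_{l+1}=z_1$, and let $d_1,\dots,d_l\in\C$. By Hermite interpolation there is a unique $(\xi_0,\dots,\xi_{2l-1})\in\C^{2l}$ for which $f(z_i)=z_{i+1}$ and $f'(z_i)=d_i$ for all $i$. It depends holomorphically on the $2l$ variables $z_i,d_i$. Hence the image of the null set $\{|d_1\cdots d_l|=1\}$ is null.
\end{proof}

The second result applies, for example, when $a_n=(n!)^{-\alpha}$ with $\alpha>0$. This includes the randomised exponential function and the much studied series $\sum\xi_nz^n/\sqrt{n!}$.

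\begin{cor}\label{Csull}
Suppose that $g$ has finite order and positive lower order. Then almost surely the function \eqref{gauss} has no wandering domains, $J(f)$ is a spider's web containing $I(f)$, and $F(f)$ has finite area.
\end{cor}

\begin{proof}
By Theorem~\ref{Tfatou} and Lemma~\ref{Lnone}, there are no wandering domains and no Baker domains. So $I(f)\subset J(f)$, and $F(f)$ has finite area by Theorem~\ref{Torbit}(c). Since there is no multiply connected Fatou component, $J(f)$ is a spider's web by \cite[Theorem 1.5(a)]{RS12}.
\end{proof}

Sullivan \cite{Su} proved that rational maps have no wandering domains, and this was extended to entire functions with finitely many singular values in \cite{EL,GK}. Later results for transcendental functions, such as \cite{BFJK,MR}, assume information about the singular orbits, while \cite{DPU,PRW} exclude wandering domains with bounded orbit. In Theorem~\ref{Tmain} the set of singular values is unbounded, by \cite[Theorem 1.8]{RS12}, and nothing is assumed about its orbits. Simply connected wandering domains do occur for functions of order zero \cite{Be11,GP}. Theorem~\ref{Tmain} shows that among functions of finite order all such examples are exceptional, whereas Baker's multiply connected wandering domains \cite{Ba76} need not be.

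Rippon and Stallard \cite[Theorem 1.9(e) and Section 8]{RS12} obtained spiders' webs from regular growth and a strong form of the pits effect of Littlewood and Offord \cite{LO}. This covers the spider's web conclusion of Theorem~\ref{Tweb} for random signs when $g$ has finite order and positive lower order. Theorem~\ref{Tweb} removes both restrictions. Thus the conclusions of the conjectures of Eremenko and Baker hold for almost every change of signs of any transcendental entire function. This is so even if we start from the counterexample to Eremenko's conjecture in \cite{MRW}, or from the functions of small growth in \cite{RS13} whose fast escaping sets are not spiders' webs.

Our proof of Theorem~\ref{Tmain} uses the finite order of $g$ in an essential way. We do not know whether that hypothesis can be removed.

\begin{thebibliography}{99}

\bibitem{Ba76} I. N. Baker, An entire function which has wandering domains, \emph{J. Austral. Math. Soc. Ser. A} 22 (1976), 173--176.

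\bibitem{Ba81} I. N. Baker, The iteration of polynomials and transcendental entire functions, \emph{J. Austral. Math. Soc. Ser. A} 30 (1981), 483--495.

\bibitem{Ba84} I. N. Baker, Wandering domains in the iteration of entire functions, \emph{Proc. London Math. Soc.} 49 (1984), 563--576.

\bibitem{BFJK} K. Bara\'nski, N. Fagella, X. Jarque and B. Karpi\'nska, Fatou components and singularities of meromorphic functions, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 150 (2020), 633--654.

\bibitem{Be93} W. Bergweiler, Iteration of meromorphic functions, \emph{Bull. Amer. Math. Soc.} 29 (1993), 151--188.

\bibitem{Be11} W. Bergweiler, An entire function with simply and multiply connected wandering domains, \emph{Pure Appl. Math. Q.} 7 (2011), 107--120.

\bibitem{BH} W. Bergweiler and A. Hinkkanen, On semiconjugation of entire functions, \emph{Math. Proc. Cambridge Philos. Soc.} 126 (1999), 565--574.

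\bibitem{BRS} W. Bergweiler, P. J. Rippon and G. M. Stallard, Multiply connected wandering domains of entire functions, \emph{Proc. London Math. Soc.} 107 (2013), 1261--1301.

\bibitem{DPU} K. Drach, L. Pardo-Sim\'on and B. U\v{c}akar, Bounded-orbit wandering domains do not exist, arXiv:2609.30103.

\bibitem{Er} A. E. Eremenko, On the iteration of entire functions, in \emph{Dynamical systems and ergodic theory}, Banach Center Publ. 23 (1989), 339--345.

\bibitem{EL} A. E. Eremenko and M. Yu. Lyubich, Dynamical properties of some classes of entire functions, \emph{Ann. Inst. Fourier} 42 (1992), 989--1020.

\bibitem{GM} J. B. Garnett and D. E. Marshall, \emph{Harmonic measure}, Cambridge University Press, 2005.

\bibitem{GP} A. Gl\"ucksam and L. Pardo-Sim\'on, Simply connected wandering domains of small order entire functions, arXiv:2511.23343.

\bibitem{GK} L. R. Goldberg and L. Keen, A finiteness theorem for a dynamical class of entire functions, \emph{Ergodic Theory Dynam. Systems} 6 (1986), 183--192.

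\bibitem{LO} J. E. Littlewood and A. C. Offord, On the distribution of zeros and $a$-values of a random integral function (II), \emph{Ann. of Math.} 49 (1948), 885--952.

\bibitem{MRW} D. Mart\'i-Pete, L. Rempe and J. Waterman, Eremenko's conjecture, wandering lakes of Wada, and maverick points, \emph{J. Amer. Math. Soc.} 38 (2025), 877--918.

\bibitem{MR} H. Mihaljevi\'c-Brandt and L. Rempe-Gillen, Absence of wandering domains for some real entire functions with bounded singular sets, \emph{Math. Ann.} 357 (2013), 1577--1604.

\bibitem{NNS} F. Nazarov, A. Nishry and M. Sodin, Log-integrability of Rademacher Fourier series, with applications to random analytic functions, \emph{St. Petersburg Math. J.} 25 (2014), 467--494.

\bibitem{PRW} N. Prochorov, L. Rempe and J. Waterman, Absence of bounded-orbit wandering domains, arXiv:2609.28279.

\bibitem{RS12} P. J. Rippon and G. M. Stallard, Fast escaping points of entire functions, \emph{Proc. London Math. Soc.} 105 (2012), 787--820.

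\bibitem{RS13} P. J. Rippon and G. M. Stallard, A sharp growth condition for a fast escaping spider's web, \emph{Adv. Math.} 244 (2013), 337--353.

\bibitem{Si11} D. J. Sixsmith, Entire functions for which the escaping set is a spider's web, \emph{Math. Proc. Cambridge Philos. Soc.} 151 (2011), 551--571.

\bibitem{Si15} D. J. Sixsmith, Julia and escaping set spiders' webs of positive area, \emph{Int. Math. Res. Not.} (2015), 9751--9774.

\bibitem{Su} D. Sullivan, Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains, \emph{Ann. of Math.} 122 (1985), 401--418.

\end{thebibliography}
\end{document}
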